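\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sp}{\mathbb S}
\newcommand{\K}{\mathbb K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\dad}{\operatorname{dad}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[The exact range of the HK conjecture]{Dynamic asymptotic dimension and the exact range of Matui's HK conjecture}
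\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which countable homology groups, and which stable homotopy types, occur for principal ample groupoids of dynamic asymptotic dimension at most $d\geq 1$. The only restrictions are the two found by B\"onicke, Dell'Aiera, Gabe and Willett. We prove that Matui's HK conjecture holds for these groupoids after inverting the primes $p\leq d/2+1$, and that none of these primes can be omitted. In particular, the integral conjecture fails for a minimal principal groupoid of dimension two, and for one of dimension three with finitely generated homology.

We also deduce that every unital UCT Kirchberg algebra has a $C^*$-diagonal with Cantor spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The dynamic asymptotic dimension $\dad(G)$ of an \'etale groupoid, due to Guentner, Willett and Yu \cite{GWY}, counts the colours needed to cut $G$ locally into compact pieces. B\"onicke, Dell'Aiera, Gabe and Willett discovered that it constrains the groupoid homology of \cite{CM,Mat12}. If $G$ is principal, ample and $\sigma$-compact with $\dad(G)\leq d$, then $H_n(G)=0$ for $n>d$ and $H_d(G)$ is torsion-free \cite[Theorem A]{BDGW}. Li later showed that $H_*(G)$ is the homology of a connective spectrum $\K(G)$ built from the compact open bisections of $G$ \cite{Li}.

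Our main result is that there are no further constraints, either on the homology or on the spectrum. In this introduction groupoids are locally compact and Hausdorff, with no countability assumption. A \emph{Cantor groupoid} will mean a second countable, minimal, principal, ample groupoid whose unit space is the Cantor set.

\begin{thmx}\label{A}
Let $d\geq1$, and let $X$ be a connective spectrum with countable homology groups. The following are equivalent.
\begin{enumerate}
\item $X\simeq\K(G)$ for a principal ample groupoid $G$ with $\dad(G)\leq d$.
\item $X\simeq\K(G)$ for a purely infinite Cantor groupoid $G$ with $\dad(G)\leq d$.
\item $H_n(X)=0$ for $n>d$, and $H_d(X)$ is torsion-free.
\end{enumerate}
In (2) the class of $G^0$ in $H_0(X)$ can be prescribed. The implication from (1) to (3) does not need countable homology.
\end{thmx}

In particular, countable abelian groups $A_0,A_1,\dots$ are the homology groups of a Cantor groupoid of dimension at most $d$ if and only if $A_n=0$ for $n>d$ and $A_d$ is torsion-free. Having control of the whole spectrum lets us decide in which dimensions the following conjecture from \cite{Mat16} holds.

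\begin{conjecture*}[Matui]
If $G$ is a second countable, minimal, essentially principal, ample groupoid with Cantor unit space, then $K_i(C^*_r(G))\cong\bigoplus_{n\geq0}H_{2n+i}(G)$ for $i=0,1$.
\end{conjecture*}

For a subring $R\subseteq\Q$, say that $G$ \emph{satisfies HK over $R$} if these groups become isomorphic after tensoring with $R$. Scarparo \cite{Sca} found counterexamples with torsion in the isotropy, and Deeley \cite{Dee} found a principal one. Chaiser \cite{Cha} then produced principal counterexamples of every dimension $d\geq4$. On the positive side, a second countable principal ample groupoid satisfies HK over $\Z$ if its dimension is at most one, or if its dimension is two and $H_2(G)$ is free \cite{BDGW}. Further low-dimensional cases are treated in \cite{Mat26}. Proietti and Yamashita \cite{PY2} proved HK over $\Q$ for second countable ample groupoids with torsion-free isotropy that satisfy the rational Baum--Connes conjecture. These results leave open dimensions two and three, and also the question of coefficient rings smaller than $\Q$, raised by Deeley and Willett \cite{DW}. We settle both in terms of the dimension.

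\begin{thmx}\label{B}
Let $d\geq1$ and let $R\subseteq\Q$ be a subring.
\begin{enumerate}
\item Suppose that every prime $p$ with $2p-2\leq d$ is invertible in $R$. Then every principal ample groupoid $G$ with $\dad(G)\leq d$ satisfies HK over $R$. Otherwise, some Cantor groupoid of dimension at most $d$ fails HK over $R$.
\item Suppose that every prime $p$ with $2p-1\leq d$ is invertible in $R$. Then every principal ample groupoid $G$ with $\dad(G)\leq d$ and $H_d(G)\otimes R$ free over $R$ satisfies HK over $R$. This applies whenever $H_d(G)$ is finitely generated. Otherwise, some Cantor groupoid of dimension at most $d$ with finitely generated homology fails HK over $R$.
\end{enumerate}
\end{thmx}

For $R=\Z$ the counterexamples are small. They show that neither the bound on the dimension nor the hypothesis on $H_2$ can be removed from \cite[Corollary C]{BDGW}.

\begin{corx}\label{C}
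There are Cantor groupoids $G_2$ and $G_3$, of dimensions two and three, that violate the HK conjecture. Their nonzero homology groups and their $K_0$-groups are
\begin{align*}
H_0(G_2)&=\Z[\tfrac15], & H_2(G_2)&=\Z[\tfrac13], & K_0(C^*_r(G_2))&\cong\{(b,a)\in\Z[\tfrac15]\oplus\Z[\tfrac13]: b\equiv a \bmod 2\},\\
H_0(G_3)&=\Z, & H_2(G_3)&=\Z/2, & K_0(C^*_r(G_3))&\cong\Z.
\end{align*}
\end{corx}

The link between the first two theorems is the following.

\begin{thmx}\label{D}
For principal ample groupoids of finite dynamic asymptotic dimension there is a natural isomorphism $KU_*(\K(G))\cong K_*(C^*_r(G))$.
\end{thmx}

This is close to \cite{PY2}, where the left side of the Baum--Connes conjecture is written as the realisation of a simplicial spectrum. It can probably be extracted from that work, and we claim only a different proof, as a short consequence of our construction.

Principal groupoid models for Kirchberg algebras with Cantor unit space were known for certain families, including the Cuntz algebras $\mathcal O_k$ with $k<\infty$ \cite{BCSS,ES1}. Models with finite-dimensional unit space were recently found for all UCT Kirchberg algebras \cite{ES2,OY}. Theorem \ref{A} makes the unit space zero-dimensional.

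\begin{corx}\label{E}
Every unital UCT Kirchberg algebra $A$ is isomorphic to $C^*_r(G)$ for a Cantor groupoid with $\dad(G)\leq2$, and with $\dad(G)\leq 1$ if $K_1(A)$ is torsion-free. In particular, $A$ has a $C^*$-diagonal with Cantor spectrum.
\end{corx}

\subsection*{Outline of the paper}
Section \ref{prelim} sets up morphisms of groupoids and Li's spectrum. In Section \ref{cells} we show that an $n$-cell can be attached to $\K(G)$, along any map, by adding to $G$ a closed piece of dimension at most $n$. The attaching map is first represented by a discrete group, using the Kan--Thurston theorem, and the group is then coned off with a groupoid version of Milnor's join construction. Section \ref{minimal} makes a groupoid minimal without changing its spectrum or raising its dimension, which completes the proof of Theorem \ref{A}. Theorems \ref{B} and \ref{D} and Corollary \ref{C} are proved in Section \ref{hk}. Section \ref{apps} contains Corollary \ref{E} and an application to uniform Roe algebras.

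\section{Groupoids and their spectra}\label{prelim}

From now on groupoids are ample, locally compact and Hausdorff, and they are second countable unless stated otherwise. We write $\cP_d$ for the class of principal groupoids of dimension at most $d$. A groupoid is \emph{acyclic} if all of its homology groups vanish, including $H_0$. The pair groupoid on a countable set $\Omega$ is $\cR_\Omega$, and $\cR=\cR_\N$. An \emph{ideal} $I$ of $G$ is the restriction of $G$ to an open invariant set, and the \emph{quotient} $G/I$ is the restriction to the complement.

\subsection{Morphisms and limits}
Let $\cB(G)$ be the inverse semigroup of compact open bisections of $G$. A \emph{morphism} $G\to H$ is a semigroup homomorphism $\cB(G)\to\cB(H)$ that preserves the empty set and disjoint unions. Open embeddings are morphisms. So are the pullbacks $G\to G\ltimes V$ along proper equivariant maps $V\to G^0$, which include the restrictions $G\to G/I$. For a discrete group $\Gamma$, a morphism $\Gamma\to G$ is a homomorphism into the topological full group of $G|_U$ for some compact open $U\subseteq G^0$. Finitely many morphisms $G\to H\times\cR$ can be added, by placing them on disjoint copies of $\N$.

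By non-commutative Stone duality \cite{LL}, a directed system of morphisms has a limit, whose semigroup of bisections is the limit of the semigroups. A limit of ideals is an ideal, and its quotient is the limit of the quotients. An \'etale groupoid with Hausdorff unit space is Hausdorff as soon as it has a Hausdorff ideal with principal quotient, because its unit space is then closed. This observation covers all the constructions below.

\subsection{Dynamic asymptotic dimension}
Let $G$ be principal. A compact open set $K=K^{-1}\subseteq G$ containing $s(K)$ makes $s(K)$ into a graph of bounded degree. A \emph{colouring} is a locally constant map $s(K)\to\{0,\dots,d\}$. It is \emph{$K$-bounded} if its monochromatic components have uniformly bounded diameter, or equivalently uniformly bounded size. After refining open covers to clopen partitions, \cite[Definition 5.1]{GWY} says that $\dad(G)\leq d$ exactly when every such $K$ has a $K$-bounded colouring.

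\begin{lemma}\label{perm}
\begin{enumerate}[(i)]
\item If $G\in\cP_d$ and $H\in\cP_e$, then $G\times H\in\cP_{d+e}$.
\item The class $\cP_d$ is closed under sequential limits. Every principal groupoid of dimension at most $d$, second countable or not, is a directed limit of members of $\cP_d$ along injective morphisms.
\item If $I$ and $G/I$ are in $\cP_d$, then so is $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is contained in \cite[Theorem A]{Bon}.

For (ii), note that $G$ is principal exactly when each $b\in\cB(G)$ is a disjoint union of an idempotent and finitely many elements of square zero. In that case, $\dad(G)\leq d$ exactly when, for each finite $F=F^{-1}\subseteq\cB(G)$, the set $\bigcup_{b\in F}s(b)$ has a clopen partition $e_0,\dots,e_d$ such that each $e_iFe_i$ generates a finite semigroup. Indeed, a finite semigroup gives a compact subgroupoid. Conversely, components of bounded size fall into finitely many isomorphism types of $F$-labelled graphs, and a bisection of a principal groupoid is determined by its action on units. Both conditions ask for finitely many witnesses for each finite set, and morphisms preserve witnesses. So the conditions pass to limits, and every countable subset of $\cB(G)$ lies in a countable Boolean inverse subsemigroup that satisfies them.

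For (iii), fix $K$. Choose a $K$-bounded colouring of $G/I$, with components of size at most $n$, and extend it to a colouring of $s(K)$. The set $N$ of points whose component has at most $n$ elements is clopen, and its complement $N'$ in $s(K)$ is a compact open subset of $I^0$. Recolour $N'$ by a colouring that is bounded for $K^{n+1}|_{N'}$. Consecutive visits of a monochromatic path to $N'$ are now joined by an element of $K^{n+1}$, so the new colouring is $K$-bounded.
\end{proof}

\subsection{The spectrum of a groupoid}
We write $M(A)$ for the Moore spectrum of an abelian group $A$. Recall that every homomorphism $A\to\pi_n(X)$ is induced by a map $\Sigma^nM(A)\to X$, and that a map of connective spectra is an equivalence if it is one on homology.

Let $\fB_G$ be the symmetric monoidal groupoid whose objects are the compact open subsets of $G^0\times\N$ and whose arrows are the compact open bisections of $G\times\cR$. Its group completion is the connective spectrum $\K(G)$. This is functorial for morphisms and commutes with directed limits. For a discrete group, $\K(\Gamma)\simeq\Sigma^\infty B\Gamma_+$ by the Barratt--Priddy--Quillen--Segal theorem. Li proved that
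\begin{equation}\label{li}
H_*(\K(G))\cong H_*(G)
\end{equation}
for every ample groupoid \cite[Theorem A]{Li}.

We need \eqref{li} to be natural for open embeddings and pullbacks, so we recall why it holds. Regard an object of $\fB_G$ as a $G$-space $P$ that is a finite disjoint union of sets $s^{-1}(U)$. Let $\fB_n$ be the groupoid of such spaces equipped with $n+1$ equivariant maps $P\to G$. Since at least one such map exists, the realisation of $B\fB_\bullet$ is equivalent to $B\fB_G$, and this persists after group completion. Passing to orbit spaces identifies $\fB_n$ with $\fB_{G^{(n)}}$, where $G^{(n)}$ is the space of composable $n$-tuples. This is a directed limit of finite powers of the groupoid of finite sets, so its spectrum is $M(C_c(G^{(n)},\Z))$. The skeletal filtration now gives the chain complex defining $H_*(G)$. Each step is natural for open embeddings and pullbacks.

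The long exact sequence and Morita invariance of homology therefore show that
\[
\K(I)\to\K(G)\to\K(G/I)
\]
is a cofibre sequence, and that $\K(G|_U)\simeq\K(G)$ if the open set $U$ meets every orbit. We also use the K\"unneth theorem \cite[Theorem 2.4]{Mat16} and the spectral sequence $H_p(\Gamma;H_q(G))\Rightarrow H_{p+q}(G\rtimes\Gamma)$ of \cite[Theorem 3.8]{Mat12}.

Finally, $G^+$ denotes $G$ with one extra unit $\infty$ that compactifies $G^0$. It has $G$ as an ideal and a point as quotient, and $\K(G^+)\simeq\K(G)\vee\Sp$. If $G$ is in $\cP_d$, then so is $G^+$.

\section{Attaching cells}\label{cells}

\subsection{Gluing along a group}
Let $E$ be a groupoid with an ideal $\Gamma\times\cR_\Omega$, where $\Gamma$ is a discrete group, and with principal quotient $Q$. Given a morphism $\rho\colon\Gamma\to G$, put $E_\rho=(G\times\cR_\Omega)\sqcup Q$. For $b\in\cB(E)$ define
\[
b^\rho=(b\cap Q)\ \cup\bigcup_{(\gamma,i,j)\in b}\rho(\gamma)\times\{(i,j)\}.
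\]
Give $E_\rho$ the topology generated by these sets and the open subsets of $G\times\cR_\Omega$. When $\Gamma$ is trivial, $\rho$ is just a compact open set $U\subseteq G^0$, and we write $E_U$.

\begin{lemma}\label{glue}
The groupoid $E_\rho$ is ample, with ideal $G\times\cR_\Omega$ and quotient $Q$. Its spectrum is the homotopy pushout of $\K(G)\leftarrow\K(\Gamma)\to\K(E)$.
\end{lemma}

\begin{proof}
The map $b\mapsto b^\rho$ preserves products, inverses and disjoint unions. So the sets $b^\rho$ and the elements of $\cB(G\times\cR_\Omega)$ form an inverse semigroup of bisections. They are a basis for an \'etale topology, since $(b\cap c)^\rho\subseteq b^\rho\cap c^\rho$ and both sides have the same intersection with $Q$. If finitely many $c_i\subseteq b$ cover $b\cap Q$, then $b\setminus\bigcup c_i$ is compact and discrete, hence finite. It follows that $b^\rho$ is compact. The unit space is Hausdorff, because any point of $\Omega$ can be deleted from a neighbourhood in $E^0$ of a point of $Q^0$.

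The morphism $E\to E_\rho$ is $\rho\times\mathrm{id}$ on the ideals and the identity on the quotients. Comparing the two cofibre sequences gives the last claim.
\end{proof}

\subsection{A principal circle}
Fix an irrational $\beta\in(0,1)$. Let $(Y,T)$ be the Sturmian system, that is, rotation by $\beta$ on the circle cut along $\Z\beta$, and fix $y_0\in Y$. Looking at the jumps of step functions shows that
\begin{equation}\label{basis}
1\quad\text{and}\quad\psi_n=1_{[0,\beta)}\circ T^n\quad(n\in\Z)
\end{equation}
form a basis of $C(Y,\Z)$. The groupoid $Z_0=\Z\ltimes Y$ is in $\cP_1$ by \cite[Theorem 3.1]{GWY}. It has $H_1=\Z$ and $H_0=\Z^2$. We want to remove $H_0$.

Let $Z$ be a principal groupoid and $\Omega$ an orbit, viewed as a discrete set. A \emph{cut} is a function $\epsilon\colon\Omega\to\{\pm\}$ such that each compact open bisection changes the sign of only finitely many points. Given a cut, put $V=\Omega\sqcup(Z^0\times\{\pm\})$. Points of $\Omega$ are isolated. A basic neighbourhood of $(z,\pm)$ consists of $U\times\{\pm\}$, for a compact open $U\ni z$, and all but finitely many points of $\Omega\cap U$ of sign $\pm$. Then $V$ is a $Z$-space and $V\to Z^0$ is proper.

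The groupoid $L=Z\ltimes V$ has ideal $\cR_\Omega$ and quotient $Z\times\{\pm\}$. The sign divides $V$ into clopen halves $V_\pm$, and all arrows between the halves lie in $\cR_\Omega$. The two copies of $Z$ give boundary maps $\partial_\pm\colon H_1(Z)\to H_0(\cR_\Omega)=\Z$. As the pullback $Z\to L$ lifts the diagonal, $\partial_-=-\partial_+$. Let $C$ be the restriction of $L$ to $\Omega\cup(Z^0\times\{+\})$. It has ideal $\cR_\Omega$ and quotient $Z$.

\begin{lemma}\label{circle}
There is $Z\in\cP_1$ whose only nonzero homology group is $H_1(Z)=\Z$, with a cut orbit for which $\partial_+$ is an isomorphism. The groupoid $C$ is then acyclic and in $\cP_1$.
\end{lemma}

\begin{proof}
Cut the orbit $\Omega_0=\{T^ny_0\}$ of $Z_0$ into $n\geq0$ and $n<0$. Then $\partial_+$ is an isomorphism, since $T$ moves exactly one point across the cut. So the corresponding groupoid $C_0$ has homology $\Z^2$, concentrated in degree zero, with a basis represented by compact open sets. A point of $\Omega_0$ has class zero.

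Suppose that $Z_k\in\cP_1$ contains $Z_0$ and has a cut orbit $\Omega_k$. Suppose also that $H_1(Z_0)\to H_1(Z_k)$ is bijective and that $H_0(Z_k)$ has a basis represented by compact open sets. Choose one such set $U$, and put $Z_{k+1}=(C_0)_U$. It lies in $\cP_1$ and contains $Z_k$ as an open subgroupoid. By Lemma \ref{glue}, $H_1$ is unchanged and
\[
H_0(Z_{k+1})=\big(H_0(Z_k)/\Z[U]\big)\oplus\Z^2 .
\]
The function $(\omega,i)\mapsto\epsilon(\omega)$ is a cut of the orbit $\Omega_k\times\Omega_0$, because the bisections $b^U$ do not move the first coordinate.

Treat the basis elements in order of appearance. Then $Z=\bigcup Z_k$ has $H_0(Z)=0$ and $H_1(Z)=\Z$, and it has no higher homology. It inherits a cut orbit, and $\partial_+$ is an isomorphism by naturality for $Z_0\subseteq Z$.
\end{proof}

We fix these $Z$, $L$ and $C$ for the rest of the paper. Call a groupoid \emph{cellular} if it is obtained from the powers $Z^k$, $k\geq0$, by products with pair groupoids, extensions, and sequential limits within a fixed $\cP_d$.

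\subsection{Coning off a group}
The next proposition is the main step. The first part of the proof imitates the cone on the Milnor join $\Gamma*\dots*\Gamma$. That cone has unwanted homology in the top degree, which we remove by a limit, since cells of higher dimension are not available.

\begin{proposition}\label{cone}
Let $n\geq2$. Let $\Gamma$ be a countable group with $H_j(\Gamma)=0$ for $j\geq n$ and $H_{n-1}(\Gamma)$ torsion-free. Then there is an acyclic groupoid $E$ with an ideal $\Gamma\times\cR$ whose quotient is cellular and in $\cP_n$.
\end{proposition}

\begin{proof}
\emph{Step 1: a star.} Take one copy of $L$ for each element of $\Gamma$, and merge their open orbits into a single orbit. This gives a groupoid $S$ with unit space $\Gamma\times V$, on which $\Gamma$ acts by translation. It has ideal $\cR_{\Gamma\times\Omega}$, and the quotient consists of copies of $Z$ indexed by $\Gamma\times\{\pm\}$. So its homology is concentrated in degree one, where it is
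\[
J=\ker\big(\Z[\Gamma\times\{\pm\}]\to\Z\big),\qquad (g,\pm)\mapsto\pm1 .
\]
The group $J$ is generated by the elements $(g,+)+(h,-)$. Each of these is the image of the generator of $H_1(Z)$ under a morphism $Z\to S$. Namely, compose the pullback $Z\to L$ with the open embedding that sends $V_+$ to $\{g\}\times V_+$ and $V_-$ to $\{h\}\times V_-$.

\emph{Step 2: the join.} Let $E_0=S^n\rtimes\Gamma$, for the diagonal action. Filter $E_0$ by the number $k$ of coordinates lying outside $\Gamma\times\Omega$. For $k=0$ we get an ideal $I$ that is discrete and transitive with isotropy $\Gamma$, so $I\cong\Gamma\times\cR$. For $k\geq1$, the group $\Gamma$ freely permutes the labels in $(\Gamma\times\{\pm\})^k$. Hence the $k$-th subquotient is a disjoint union of copies of $Z^k\times\cR_{\Omega'}$ for a countable set $\Omega'$. By Lemma \ref{perm}, $E_0/I$ is cellular and in $\cP_n$. Restriction to the copies in the top subquotient, $k=n$, gives morphisms $q_j\colon E_0\to Z^n\times\cR$ that vanish on $I$.

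\emph{Step 3: homology.} The homology of $S^n$ is $J^{\otimes n}$, in degree $n$. Tensor the sequence $0\to J\to\Z[\Gamma\times\{\pm\}]\to\Z\to0$ with the powers of $J$. The middle terms are free $\Z\Gamma$-modules, so
\[
H_j(\Gamma;J^{\otimes n})\cong H_{j+n}(\Gamma)=0\qquad(j\geq1).
\]
Thus the homology of $E_0$ is concentrated in degree $n$, where it is the group $N$ of coinvariants of $J^{\otimes n}$.

Every element of $N$ is the image of the generator of $H_n(Z^n)$ under a morphism $Z^n\to E_0\times\cR$. Indeed, products of the morphisms from Step 1 give a generating set of $N$. Morphisms can be added. Negatives are obtained by exchanging two factors of $Z^n$, which acts by $-1$ on $H_n(Z^n)$.

\emph{Step 4: killing one class.} The subquotients with $k<n$ have no homology in degree $n$, with coefficients in $\Z$ or in $\Z/p$. For $k=0$ this is the hypothesis on $\Gamma$. So the map $(q_j)_j\colon N\to\bigoplus_j\Z$ is injective, and it remains injective modulo every prime. Hence each nonzero $x\in N$ can be written as $mx'$, where the integers $q_j(x')$ have no common factor. Choose finitely many integers $c_j$ with $\sum c_jq_j(x')=1$, and morphisms $\ell_j\colon Z^n\to E_0\times\cR$ representing $-c_jx'$. Let $\iota\colon E_0\to E_0\times\cR$ be the standard inclusion. Identifying $\cR\times\cR$ with $\cR$, form the sum
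\[
\theta_x=\iota\oplus\bigoplus_j(\ell_j\times\mathrm{id}_\cR)\circ q_j\colon E_0\to E_0\times\cR .
\]
On homology, $\theta_x$ sends $x$ to $x-mx'=0$. On $I$ it agrees with a standard inclusion. Put $\theta_0=\iota$.

\emph{Step 5: the limit.} Let $E$ be the limit of a sequence
\[
E_0\to E_0\times\cR\to E_0\times\cR^2\to\cdots
\]
of morphisms of the form $\theta_x\times\mathrm{id}$. As $N$ is countable, we can choose them so that every class at every stage is eventually killed. Then $E$ is acyclic. The limit of the ideals $I\times\cR^k$ is isomorphic to $\Gamma\times\cR$. The quotient is a limit of the groupoids $(E_0/I)\times\cR^k$, so it is cellular and in $\cP_n$.
\end{proof}

\subsection{Realising spectra}

\begin{theorem}\label{attach}
Let $G\in\cP_d$ and $n\geq1$. Let $A$ be a countable torsion-free abelian group, assumed free if $n=1$, and let $\alpha\colon\Sigma^{n-1}M(A)\to\K(G)$ be a map. Then there is $G'\in\cP_{\max(d,n)}$, having $G\times\cR$ as an ideal with cellular quotient, such that $\K(G)\to\K(G')$ is the cofibre of $\alpha$.
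\end{theorem}

\begin{proof}
Let $n=1$. By passing to a limit we may assume that $A=\Z$. Then $\alpha$ is a class $[U]-[U']$, with $U,U'$ compact open in $G^0\times\N$. Add an isolated unit $*$ to $G\times\cR$. Glue in one copy of $C$ along $U\cup\{*\}$ and then another along $U'\cup\{*\}$. Since $C$ is acyclic, Lemma \ref{glue} shows that the resulting spectrum is the cofibre of $\alpha$.

Let $n\geq2$, and put $\widehat G=(G\times\cR)^+$. Its topological full group $F$ is the union of the automorphism groups $F(U)$ of the objects $U$ of $\fB_G$. The tautological morphism $F\to\widehat G$ commutes with the morphisms from both sides to the point. Taking fibres over $\K(\mathrm{point})=\Sp$ gives a map $\Sigma^\infty BF\to\K(G)$, with adjoint
\[
\gamma\colon BF\to\Omega^\infty_0\K(G).
\]
On $BF(U)$ this is the canonical map into the component of $[U]$, translated to the base component. The group completion theorem, in the form \cite[Theorem 1.1]{RW}, says that these canonical maps induce in the limit an isomorphism on homology with all local coefficients. So $\gamma$ is acyclic.

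Let $W$ be a connected complex with $\Sigma^\infty W\simeq\Sigma^{n-1}M(A)$, obtained by attaching $n$-cells to a wedge of $(n-1)$-spheres along a free resolution of $A$. Let $W'$ be the homotopy pullback of $\gamma$ along the adjoint $W\to\Omega_0^\infty\K(G)$ of $\alpha$. Then $W'\to W$ is acyclic. By the Kan--Thurston theorem \cite{KT}, there are a group $\Gamma$ and a homology equivalence $B\Gamma\to W'$. The homology is countable and commutes with directed unions, so we may replace $\Gamma$ by a countable subgroup with the same homology.

The map $B\Gamma\to W'\to BF$ defines a morphism $\rho\colon\Gamma\to\widehat G$. On fibres over $\Sp$, the map $\K(\rho)$ is $\Sigma^\infty B\Gamma\to\K(G)$, which by construction is equivalent to $\alpha$. Hence $\K(\rho)$ and $\alpha$ have the same cofibre. The group $\Gamma$ satisfies the hypotheses of Proposition \ref{cone}. Take $E$ from that proposition and put $G'=E_\rho$. Lemmas \ref{glue} and \ref{perm} complete the proof.
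\end{proof}

\begin{corollary}\label{real}
If $d\geq1$ and $X$ satisfies condition (3) of Theorem \ref{A}, with countable homology, then $X\simeq\K(G)$ for some nonempty $G\in\cP_d$.
\end{corollary}

\begin{proof}
Let $d=1$. The Hurewicz map $\pi_1(X)\to H_1(X)$ is onto, and its kernel is killed by $2$. It splits, since $H_1(X)$ is torsion-free and bounded pure subgroups are summands \cite[Theorem 27.5]{Fuchs}. So $X\simeq M(H_0(X))\vee\Sigma M(H_1(X))$.

The first summand is realised by attaching $1$-cells to a nonempty discrete space along a free resolution of $H_0(X)$. The group $H_1(X)$ can be totally ordered, and is then a dimension group \cite{EHS}. So it is $H_0(D)$ for an AF groupoid $D\in\cP_0$, and $Z\times D$ realises the second summand. Take the disjoint union.

For $d\geq2$, choose a CW structure on $X$ with countably many cells, all of nonnegative dimension. The skeleton $X^{(d-1)}$ is realised in $\cP_{d-1}$ by induction. The homology of $X/X^{(d-1)}$ is concentrated in degree $d$. It is an extension $A$ of a subgroup of the free group $H_{d-1}(X^{(d-1)})$ by $H_d(X)$, so it is torsion-free. Thus $X$ is the cofibre of a map $\Sigma^{d-1}M(A)\to X^{(d-1)}$, and Theorem \ref{attach} applies.
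\end{proof}

\section{Minimal models}\label{minimal}

The goal of this section is the following proposition, from which Theorem \ref{A} follows by iteration. The construction is a groupoid version of the Toeplitz--Pimsner algebras used by Kumjian \cite{Kum}. That version has periodic points, and we blow each of them up to a Sturmian system.

\begin{proposition}\label{isometry}
Let $d\geq1$, let $G\in\cP_d$ have compact unit space, and let $U\subseteq G^0$ be nonempty and clopen. There are $G^\sharp\in\cP_d$ and an injective morphism $G\to G^\sharp$ with the following properties.
\begin{enumerate}[(i)]
\item Some bisection of $G^\sharp$ moves the image of $G^0$ into the image of $U$.
\item The map $H_n(G)\to H_n(G^\sharp)$ is bijective for $n\geq1$, and is injective with free cokernel for $n=0$.
\end{enumerate}
\end{proposition}

\subsection{Adjoining an isometry}
Fix $a_0\in U$, and let $O$ be its orbit, viewed as a discrete set. Let
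\[
P=O^\N\sqcup\bigsqcup_{n\geq0}O^n\times G^0 .
\]
We think of its points as infinite words in $O$ and finite words ending in a point of $G^0$. For $w\in O^n$ and a clopen set $U'\subseteq G^0$, let $[w,U']$ be the set of words that begin with $w$ and have a next letter lying in $U'$. The ultrafilters on the Boolean algebra generated by these cylinders correspond exactly to the words. So $P$ is a compact zero-dimensional space, in which the finite words are dense. The cylinders are closed under nonempty intersections, so they span $C(P,\Z)$.

For an eventually periodic infinite word $x$, let $\ell(\xi,x)$ be the largest $n$ with $\xi\in[x_1\cdots x_n,G^0]$. This is locally constant for $\xi\neq x$. Let $\cA$ be the ring of functions on the set of finite words generated by $C(P,\Z)$ and the functions
\[
\xi\mapsto\psi\big(T^{\ell(\xi,x)}y_0\big),\qquad\psi\in C(Y,\Z),\quad x\text{ eventually periodic}.
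\]
Write $\cA=C(\widetilde P,\Z)$ with $\widetilde P$ compact and zero-dimensional. An element of $\cA$ extends to a locally constant function off finitely many such $x$. Near each of them it has the displayed form, for a unique $\psi$. So $\widetilde P\to P$ has fibre $Y$ over eventually periodic words and is one-to-one elsewhere, and
\begin{equation}\label{quot}
\cA/C(P,\Z)\cong\bigoplus_xC(Y,\Z)/\Z .
\end{equation}

As $\ell(a\xi,ax)=\ell(\xi,x)+1$, we have $\widetilde P=G^0\sqcup(O\times\widetilde P)$, where the second part is open and has the product topology. The shift $\sigma\colon O\times\widetilde P\to\widetilde P$ acts by $T^{-1}$ on the nontrivial fibres. So it has no periodic points. The groupoid $G$ acts on $\widetilde P$ by moving the first letter. The transformation groupoid $\widetilde G=G\ltimes\widetilde P$ has ideal $\cR_O\times\widetilde P$ and quotient $G$, and the pullback $G\to\widetilde G$ splits the quotient.

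Put $v(\xi)=a_0\xi$, and let $G^\sharp$ be the groupoid of germs generated by $\widetilde G$ and $v$. The morphism $G\to\widetilde G\to G^\sharp$ satisfies (i), by the bisection $v$.

Call the $\widetilde G$-orbits \emph{blocks}, and join each point $\xi$ to $v\xi$ by an edge. A block contains at most one point of the form $v\xi$, which we call its \emph{exit}. Orient the edge from $v\xi$ to $\xi$. In the resulting graph of blocks, each vertex has at most one outgoing edge. There is no oriented cycle, since $\sigma$ has no periodic points. So this graph is a forest.

A word in the generators that fixes a point describes a closed walk in this forest. If it involves $v$, it therefore contains a subword $v^{-1}gv$ or $vgv^{-1}$ in which $g\in\cB(\widetilde G)$ fixes the relevant point. As $\widetilde G$ is principal, this subword can be cancelled on a neighbourhood. By induction the word is the identity near the point. Thus $G^\sharp$ is principal, and it contains $\widetilde G$ as an open subgroupoid.

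\subsection{Homology}
The blocks in one orbit of $G^\sharp$ form a tree, whose edges are indexed by the points of the orbit. The augmented chain complexes of these trees are the stalks of an exact sequence of $G^\sharp$-modules
\[
0\to\Z[G^\sharp]\to\Z[G^\sharp]\otimes_{\Z[\widetilde G]}\cA\to\cA\to0,
\]
where $\Z[\,\cdot\,]$ denotes the convolution ring. By Shapiro's lemma \cite{CM,Mil}, $H_n(\widetilde G)\cong H_n(G^\sharp)$ for $n\geq2$, and there is an exact sequence
\[
0\to H_1(\widetilde G)\to H_1(G^\sharp)\to\cA\xrightarrow{\ \delta\ }H_0(\widetilde G)\to H_0(G^\sharp)\to0,
\]
with $\delta(\phi)=[\phi]-[v_*\phi]$.

The splitting above gives $H_*(\widetilde G)=H_*(G)\oplus\cA$, with $\cA$ in degree zero. The $\cA$-component of $\delta$ is $\tau-1$, where
\[
(\tau\phi)(\xi)=\sum_{a\in O}\big(\phi(a\xi)-\phi(a)\big)
\]
and $\phi(a)$ is the value at the one-letter word $a\in G^0$. So (ii) follows once we show that $\tau-1$ is injective with free cokernel.

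On a cylinder $[w,U']$, the map $\tau$ deletes the first letter of $w$, and it gives zero if $w$ is empty. Thus $\tau$ is locally nilpotent on $C(P,\Z)$, and $\tau-1$ is bijective there. By \eqref{basis}, the quotient \eqref{quot} has a basis $(x,\psi_n)$, on which $\tau(x,\psi_n)=(\sigma x,\psi_{n+1})$. This map of the basis has no periodic points. So on the quotient, $\tau-1$ is the boundary map of a forest, and it is injective with free cokernel. The snake lemma now proves (ii).

\subsection{Dimension}
It remains to show that $\dad(G^\sharp)\leq d$. The argument adapts the known estimates for amalgamated products and tree-graded spaces \cite{Dra,BH}, with markers of the kind used in \cite{CJMST}.

Let $K=K^{-1}\subseteq G$ be compact open and contain $G^0$. Make $\widetilde P$ a graph, using the arrows of $K$ and the edges from $v\xi$ to $\xi$, and give it the path metric. Each compact subset of $G^\sharp$ moves points by at most $t$, for some such $K$ and some integer $t\geq1$. So it suffices to find a colouring for which monochromatic \emph{$t$-chains}, meaning sequences with steps of length at most $t$, have uniformly bounded diameter.

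In this subsection a block means a component for the arrows of $K$ alone. Blocks still form a forest, and each has at most one exit. A point is \emph{below} an exit $x$ if the oriented path of blocks starting at its own block uses the edge at $x$. Every path from a point below $x$ to a point not below $x$ passes through $x$. Let $h(\xi)$ be the distance from $\xi$ to the exit of its block, or $\infty$ if there is none. The sets $\{h\leq n\}$ are clopen. By pulling back from $G$, choose a colouring $\chi_0$ with values in $\{0,\dots,d\}$ for which monochromatic $t$-chains within a block have diameter at most some constant $D$.

\emph{Markers.} Let $f$ be the restriction of $\sigma$ to $\{h\leq3t\}$. Call the points $f^i\xi$ with $1\leq i\leq3t$ that are defined the \emph{successors} of $\xi$. As $f$ has no periodic points, compactness gives a locally constant $c\colon\widetilde P\to\{1,\dots,q\}$ whose value at each point differs from its values at the successors. Let $W_0$ be the set of points at which $c$ is smaller than at all successors. Let $W$ be the set of points of $W_0$ with no successor in $W_0$. Both sets are clopen.

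From any point we reach $W_0$ by repeatedly passing to a successor where $c$ is smaller. From there we reach $W$ by repeatedly passing to a successor in $W_0$, which makes $c$ larger. So, with $m=6qt$,
\begin{equation}\label{hit}
\text{every }\xi\text{ has an iterate }f^j\xi\in W\text{ with }0\leq j\leq m .
\end{equation}
Call the exit $v\eta$ \emph{marked} if $\eta\in W$. No point of $W$ has a successor in $W$. Hence each point lies at distance at most $3t$ below at most one marked exit.

\emph{The colouring.} Define $\chi(\xi)$ by the first of the following rules that applies.
\begin{enumerate}[(a)]
\item If $\xi$ is below a marked exit at a distance in $(t,2t]$, then $\chi(\xi)=0$. If the distance is in $(2t,3t]$, then $\chi(\xi)=1$.
\item If $h(\xi)\leq t$, then $\chi(\xi)=\chi(\sigma\xi)$.
\item Otherwise, $\chi(\xi)=\chi_0(\xi)$.
\end{enumerate}
Put $k=m+3t+2$, and suppose that rule (b) were used at each of $\xi,\sigma\xi,\dots,\sigma^k\xi$. By \eqref{hit}, $\sigma^j\xi\in W$ for some $j$ with $3t+2\leq j\leq k$. Consider the distances from $\sigma^{j-1}\xi,\dots,\sigma\xi,\xi$ to the marked exit $v\sigma^j\xi$. The first is at most $t$, and each step adds between $1$ and $t+1$. So one of them lies in $(t,3t]$, and rule (a) applies there, a contradiction. Thus the recursion stops after boundedly many steps, and $\chi$ is well defined and locally constant.

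Fix a monochromatic $t$-chain and two of its points $\xi,\xi'$.

\emph{The geodesic from $\xi$ to $\xi'$ meets boundedly many blocks.} Suppose the chain contains a point at distance more than $3t$ below a marked exit. Then it stays below that exit, since otherwise it would meet both shells in rule (a). Starting from $\xi$, the geodesic first leaves blocks through the exits $v\sigma\xi,v\sigma^2\xi,\dots$, and then enters blocks through their exits. The $j$-th exit in the first part is at distance at least $j-1$ from $\xi$, and $\xi'$ is not below it. So it is unmarked if $j\geq3t+2$. By \eqref{hit}, the first part has fewer than $k$ exits. The same holds starting from $\xi'$.

\emph{The geodesic has bounded length in each block $B$.} Project the chain to its nearest points in $B$. The result is a $t$-chain, and the part of the geodesic in $B$ joins two of its points. We may assume that the projected chain is not constant. Then each of its points $x$ is the projection of an endpoint $\zeta$ of a step whose two ends have different projections. Such a $\zeta$ is within distance $t$ of $x$.

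Suppose that $h(x)>3t$. Then $x$ is not the exit, so $\zeta=x$ or $\zeta$ is below $vx$. Consider the points $\zeta,\sigma\zeta,\dots,x$. Any exit above one of them is either between it and $x$, and so at distance at most $t$, or at distance more than $3t$. So rule (a) applies to none of them. Rule (b) applies to all but $x$, and rule (c) applies to $x$. Hence $\chi_0(x)=\chi(\zeta)$.

Thus all points of the projected chain with $h>3t$ have the same $\chi_0$-colour. Either the projected chain avoids $\{h\leq3t\}$ and has diameter at most $D$, or it lies in $\{h\leq4t+D\}$. In both cases its diameter is at most $2D+8t$.

The two bounds together bound the distance from $\xi$ to $\xi'$. This completes the proof of Proposition \ref{isometry}. \qed

\subsection{Proof of Theorem \ref{A}}
Clearly (2) implies (1). For second countable groupoids, (1) implies (3) by \cite[Theorem A]{BDGW} and \eqref{li}. The general case follows from Lemma \ref{perm}(ii), since vanishing and torsion-freeness pass to directed limits.

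Assume (3), and take $G\in\cP_d$ from Corollary \ref{real}. Given a nonempty compact open $U\subseteq G^0$, apply Proposition \ref{isometry} to $G^+$. The composite $G\to(G^+)^\sharp$ is bijective on $H_n$ for $n\geq1$. On $H_0$ it is the inclusion of a summand with free complement. Attach $1$-cells along a basis of the complement, using Theorem \ref{attach}. We obtain an injective morphism $G\to G'$, with $G'\in\cP_d$, that induces an equivalence of spectra. In $G'$, the image of any compact open subset of $G^0$ can be moved into the image of $U$.

Iterate this construction. Arrange that for every nonempty compact open set of units at every stage, its image is used as $U$ infinitely often. The limit $G_\infty$ is in $\cP_d$, and $\K(G_\infty)\simeq X$. In $G_\infty$, any compact open set of units can be moved into any nonempty one. As there is more than one unit, $G_\infty$ is minimal and purely infinite, and it has no isolated units.

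Every class in $H_0(G_\infty)$ is represented by a nonempty compact open set. For sums, move the sets apart. For $-[U]$, remove two disjoint copies of $U$ from $U$, leaving a nonempty remainder. The restriction of $G_\infty$ to a set representing the prescribed class is the required Cantor groupoid. \qed

\section{The HK conjecture}\label{hk}

\subsection{Comparison with operator $K$-theory}
The full $C^*$-algebra $C^*(G)$ is universal for representations of $\cB(G)$ that are additive on disjoint unions. So it is functorial for morphisms and commutes with directed limits. It also takes ideals to short exact sequences. Members of $\cP_d$ are amenable, as noted in \cite[Section 4.4]{BDGW}, so for them $C^*(G)=C^*_r(G)$.

The same equality holds without second countability. Indeed, write $G$ as a limit of groupoids $G_\lambda\in\cP_d$ as in Lemma \ref{perm}(ii). The map $C^*_r(G_\lambda)=C^*(G_\lambda)\to C^*_r(G)$ is injective on $C_0(G_\lambda^0)$. It is therefore injective, because $G_\lambda$ is principal.

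Let $K(A)$ be the $K$-theory spectrum of a $C^*$-algebra, which is naturally a $KU$-module \cite{LN}. Sending a compact open set to the projective module of its characteristic function is a symmetric monoidal functor on $\fB_G$. It induces a natural map $\K(G)\to K(C^*(G))$, and hence a natural $KU$-linear map
\[
\kappa_G\colon\K(G)\wedge KU\to K(C^*(G)).
\]

\begin{proof}[Proof of Theorem \ref{D}]
We show that $\kappa_G$ is an equivalence. By continuity we may assume that $G\in\cP_d$, with $d\geq1$. Let $\mathcal N$ be the class of groupoids in $\bigcup_e\cP_e$ for which $\kappa$ is an equivalence. It contains the point and is closed under sequential limits within a fixed $\cP_e$. Membership is unaffected by taking the product with a pair groupoid. If two of $I$, $H$ and $H/I$ are in $\mathcal N$, then so is the third.

Amenable groupoids satisfy the strong Baum--Connes conjecture \cite{Tu}. So for $H\in\cP_e$ there is a convergent spectral sequence $H_p(H;K_q(\mathbb C))\Rightarrow K_{p+q}(C^*_r(H))$ \cite[Theorem A]{PY1}. Hence $\mathcal N$ contains all acyclic members of $\cP_e$, as both sides of $\kappa$ vanish for them. The groupoid $C\times Z^{k-1}$ is acyclic, with ideal $\cR_\Omega\times Z^{k-1}$ and quotient $Z^k$. By induction $Z^k\in\mathcal N$, and so all cellular groupoids are in $\mathcal N$.

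Now apply Theorem \ref{attach} to $G$ successively for $n=1,\dots,d$, each time with a free group $A$ that maps onto $\pi_{n-1}$ of the current spectrum. The result is in $\cP_d$ and has homology concentrated in degree $d$, where it is torsion-free. Its spectrum is thus $\Sigma^dM(A')$ with $A'$ torsion-free. One more application, with $n=d+1$ and $\alpha$ the identity, gives an acyclic groupoid. This groupoid is in $\mathcal N$. None of the steps changes membership of $\mathcal N$, so $G\in\mathcal N$.
\end{proof}

\subsection{The conjecture away from small primes}
The following argument is of a standard kind in stable homotopy theory. Write $ku_R$ for connective $K$-theory with coefficients in $R$. We use Serre's theorem \cite{Ser} that $\pi_j(\Sp)$ is finite for $j>0$ and has no $p$-torsion for $0<j<2p-3$.

\begin{lemma}\label{section}
Let $e\geq1$, and suppose that every prime $p$ with $2p-3<e$ is invertible in $R$. For every connective spectrum $X$, the map $\pi_n(X\wedge ku_R)\to H_n(X;R)$ is split surjective for $n\leq e$ and surjective for $n=e+1$.
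\end{lemma}

\begin{proof}
By Serre's theorem there is a cofibre sequence $\Sigma^eH\pi\to\tau_{\leq e}\Sp_R\to HR$ with $\pi$ finite. The composite $\Sigma^eH\pi\to\tau_{\leq e}\Sp_R\to\tau_{\leq e}ku_R$ is determined by its effect on $\pi_e$. This is zero, since $\pi_e(ku_R)$ is torsion-free. So the unit factors through a map $HR\to\tau_{\leq e}ku_R$, which is a section of the projection to $HR$. Finally, $X\wedge ku_R\to X\wedge\tau_{\leq e}ku_R$ is bijective on $\pi_n$ for $n\leq e$ and surjective for $n=e+1$.
\end{proof}

\begin{proof}[Proof of the positive statements in Theorem \ref{B}]
Put $X=\K(G)$ and $A_n=H_n(G)\otimes R$, which vanishes for $n>d$. In case (1), apply Lemma \ref{section} with $e=d$. In case (2) we may assume that $d\geq2$, since (1) covers $d=1$. Apply the lemma with $e=d-1$, and use that $A_d$ is free. In either case we get sections $A_n\to\pi_n(X\wedge ku_R)$ for all $n$.

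Realise the sections by maps from Moore spectra, and extend them $ku$-linearly to
\[
\bigvee_n\Sigma^nM(A_n)\wedge ku\to X\wedge ku_R .
\]
After base change along $ku\to H\Z$, this map induces the identity of each $A_n$. Both modules are connective, so the map is an equivalence. Inverting the Bott element gives $KU_i(X)\otimes R\cong\bigoplus_nA_{2n+i}$. Now apply Theorem \ref{D}.

If $H_d(G)$ is finitely generated, then it is free, because it is torsion-free.
\end{proof}

\subsection{Counterexamples}
Fix a prime $p$. The first $p$-torsion class $\alpha_1\in\pi_{2p-3}(\Sp)$, which is $\eta$ when $p=2$, has order $p$ and nonzero complex $e$-invariant \cite{Ada}. The latter means that the degree zero part of the Chern character takes a non-integral value on $KU_0$ of the cofibre of $\alpha_1$. Extend $\alpha_1$ to a map $\Sigma^{2p-3}M(\Z/p)\to\Sp$, and let $X_p$ be the cofibre.

\begin{lemma}\label{finite}
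The nonzero homology groups of $X_p$ are $H_0=\Z$ and $H_{2p-2}=\Z/p$. We have $KU_0(X_p)\cong\Z$, and the bottom cell represents $p$ times a generator.
\end{lemma}

\begin{proof}
The cofibre sequence $\Sp\to X_p\to\Sigma^{2p-2}M(\Z/p)$ gives the homology, and an exact sequence $0\to\Z\to KU_0(X_p)\to\Z/p\to0$. The character $KU_0(X_p)\to H_0(X_p;\Q)=\Q$ is the inclusion on the subgroup $\Z$. If the sequence split, this character would take only integral values. It does not, because $X_p$ contains the cofibre of $\alpha_1$. A non-split extension of $\Z/p$ by $\Z$ is infinite cyclic.
\end{proof}

\begin{lemma}\label{infinite}
Let $A$ and $B$ be countable torsion-free abelian groups with $A/pA\cong B/pB\cong\Z/p$ and $\Hom(A,B)=\Hom(B,A)=0$. There is a connective spectrum $X$ whose nonzero homology groups are $H_0=B$ and $H_{2p-2}=A$, and for which
\[
KU_0(X)\cong B\times_{\Z/p}A\not\cong B\oplus A .
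\]
\end{lemma}

\begin{proof}
Smash the cofibre sequence for $X_p$ with $M(B)$, to get
\[
M(B)\to X_p\wedge M(B)\to\Sigma^{2p-2}M(B/pB).
\]
By Lemma \ref{finite}, on $KU_0$ this is the extension $0\to B\xrightarrow{p}B\to B/pB\to0$. Let $X$ be the homotopy pullback along a map $\Sigma^{2p-2}M(A)\to\Sigma^{2p-2}M(B/pB)$ that induces a surjection $A\to B/pB$. Then $X$ has the stated homology, and
\[
0\to B\to KU_0(X)\to A\to0
\]
is the pulled back extension. It does not split, since a splitting would lift $A\to B/pB$ to a nonzero homomorphism $A\to B$.

Suppose that $KU_0(X)\cong B\oplus A$ abstractly. As $\Hom(B,A)=0$, the subgroup $B$ lies in the summand $B$, and the summand $B$ maps to zero in the quotient $A$. So the two copies of $B$ coincide and the extension splits, a contradiction.
\end{proof}

\begin{proof}[Proof of the negative statements in Theorem \ref{B}]
Let $p$ be a prime that is not invertible in $R$. If $2p-1\leq d$, then Theorem \ref{A} realises $X_p$ by a Cantor groupoid of dimension at most $d$. By Theorem \ref{D} and Lemma \ref{finite}, its $K_0$-group tensored with $R$ is $R$. Its even homology tensored with $R$ is $R\oplus\Z/p$. This proves the claim in (2).

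Suppose that $2p-2\leq d$. Choose $p$-adic integers $\lambda,\mu$ that are algebraically independent over $\Q$, and put
\[
A=\Z_p\cap(\Q+\Q\lambda),\qquad B=\Z_p\cap(\Q+\Q\mu).
\]
These are $R$-modules. They are pure subgroups of $\Z_p$ containing $\Z$, so $A/pA\cong B/pB\cong\Z/p$. Any homomorphism between them is $p$-adically continuous, and hence is multiplication by a scalar. A nonzero one would give $\lambda\in\Q(\mu)$ or $\mu\in\Q(\lambda)$. So Lemma \ref{infinite} applies. Theorem \ref{A} realises the resulting spectrum in dimension at most $d$, and by Theorem \ref{D} the groupoid fails HK over $R$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Take $p=2$. For $G_2$, use Lemma \ref{infinite} with $A=\Z[\frac13]$ and $B=\Z[\frac15]$. For $G_3$, use $X_2$. Theorem \ref{A} gives dimensions at most two and three. They cannot be smaller, by the positive statements in Theorem \ref{B}.
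\end{proof}

\begin{remark}
All of these counterexamples are purely infinite. Our method does not decide whether the HK conjecture can fail for an almost finite principal groupoid of dimension two or three.
\end{remark}

\section{Examples and applications}\label{apps}

\subsection{Kirchberg algebras}
\begin{proof}[Proof of Corollary \ref{E}]
Put $X=M(K_0(A))\vee\Sigma M(K_1(A))$. It satisfies condition (3) of Theorem \ref{A} for $d=2$, and for $d=1$ if $K_1(A)$ is torsion-free. Realise it by a purely infinite Cantor groupoid $G$ with $[G^0]=[1_A]$. By Theorem \ref{D}, $C^*_r(G)$ and $A$ have isomorphic $K$-theory, by an isomorphism that matches the units.

The groupoid $G$ is minimal, principal, amenable and locally contracting. So $C^*_r(G)$ is simple, nuclear and purely infinite \cite{AD}, and it satisfies the UCT \cite{Tu}. The Kirchberg--Phillips theorem \cite{Phi} gives $A\cong C^*_r(G)$. Since $G$ is principal, $C(G^0)$ is a $C^*$-diagonal.
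\end{proof}

\subsection{Uniform Roe algebras}
Theorem \ref{B} needs no countability, so it applies directly to coarse groupoids. The next statement extends the computations in \cite[Corollary H]{BDGW} to all finite dimensions, at the cost of inverting finitely many primes.

\begin{corollary}
Let $\Lambda$ be a bounded geometry metric space of asymptotic dimension at most $d$, where $d\geq1$. Let $R=\Z[1/p: p\text{ prime},\ p\leq d/2+1]$. Then
\[
K_i(C^*_u(\Lambda))\otimes R\cong\bigoplus_{n\geq0}H^{\mathrm{uf}}_{2n+i}(\Lambda)\otimes R,\qquad i=0,1 .
\]
\end{corollary}

\begin{proof}
The coarse groupoid of $\Lambda$ is principal and ample, and its reduced $C^*$-algebra is $C^*_u(\Lambda)$. Its dynamic asymptotic dimension is the asymptotic dimension of $\Lambda$ \cite[Theorem 6.4]{GWY}. Its homology is the uniformly finite homology of $\Lambda$ \cite[Theorem G]{BDGW}. Apply Theorem \ref{B}(1).
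\end{proof}

\end{document}
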